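\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\hreg}{hreg}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\projdim}{proj\,dim}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\EE}{\mathbb E}
\newcommand{\ov}{\overline}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

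\title{The range of Stanley depth for squarefree ideals and their quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every pair of integers $(a,b)$ occurs as
$(\sdepth I-\depth I,\ \sdepth S/I-\depth S/I)$ for a squarefree monomial ideal $I$ in $O(|a|+|b|+1)$ variables. This number of variables is optimal up to a constant factor. In particular, Stanley's conjecture for ideals, Herzog's conjecture $\sdepth I\geq\sdepth S/I$ and Katth\"an's conjecture $\sdepth S/I\geq \depth S/I-1$ are false. The Alexander dual statement holds for $h$-regularity and regularity. We also prove that every two-dimensional Cohen--Macaulay complex is partitionable.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S=K[x_1,\ldots,x_n]$ be a polynomial ring over a field $K$, and let $M$ be a finitely generated $\mathbb Z^n$-graded $S$-module. A \emph{Stanley decomposition} writes $M$ as a finite direct sum of vector spaces $\bigoplus_i m_iK[Z_i]$, where $m_i$ is homogeneous, $Z_i$ is a set of variables, and $m_iK[Z_i]$ is free of rank one over $K[Z_i]$. The \emph{Stanley depth} $\sdepth M$ is the largest possible value of $\min_i|Z_i|$. The \emph{$h$-regularity} $\hreg M$ is the smallest possible value of the maximal total degree of the $m_i$.

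Stanley \cite{St} conjectured that $\sdepth M\geq\depth M$. Soleyman Jahan \cite[Theorem 3.7]{SJ} proved that squarefree Stanley decompositions of a squarefree module correspond to those of its Alexander dual. Under this correspondence Stanley's inequality becomes $\hreg M\leq\reg M$, which he conjectured for all $M$. Okazaki and Yanagawa \cite{OY} extended the duality beyond the squarefree case. Duval, Goeckner, Klivans and Martin \cite{DGKM} then found a three-dimensional Cohen--Macaulay complex which is not partitionable. Its Stanley--Reisner ring has depth $4$ and Stanley depth $3$. Thus Stanley's inequality fails for quotients $S/I$, and Soleyman Jahan's inequality fails for ideals.

This example left open the following inequalities for a monomial ideal $I$:
\begin{align}
\sdepth I&\geq\depth I, \label{c1}\\
\sdepth I&\geq\sdepth S/I, \label{c2}\\
\sdepth S/I&\geq\depth S/I-1, \label{c3}\\
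\hreg S/I&\leq\reg S/I. \label{c4}
\end{align}
Here \eqref{c1} and \eqref{c4} are cases of the two conjectures above, \eqref{c2} was conjectured by Herzog \cite{H}, and \eqref{c3} by Katth\"an \cite{K2}. Katth\"an \cite{K1} verified \eqref{c1} for ideals with at most seven generators, and Keller and Young \cite{KY} verified \eqref{c2} for squarefree ideals in at most seven variables. We know of no earlier counterexample to any of the four.

Our main result, Theorem \ref{main}, determines all possible differences between these invariants. There is an absolute constant $C$ such that, for any integers $a,b$ and any $n\geq C(|a|+|b|+1)$, some squarefree monomial ideal $I\subset S$ satisfies
\[
\sdepth I=\depth I+a\qquad\text{and}\qquad \sdepth S/I=\depth S/I+b.
\]
The corresponding statement holds for $\hreg$ and $\reg$. Hence each of \eqref{c1}--\eqref{c4} fails by an amount linear in $n$, which is the largest possible order, see Corollary \ref{false}.

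In Section 1 we use Soleyman Jahan's duality to translate the problem into one about interval partitions. Section 2 contains the main construction, a squarefree ideal $I$ for which $\hreg S/I$ is much larger than both $\reg I$ and $\hreg I$, see Theorem \ref{big}. In Section 3 we combine it with two simpler constructions to prove the main result.

The last section goes in the positive direction. We prove in Theorem \ref{two} that all two-dimensional Cohen--Macaulay complexes are partitionable. This answers a question recorded in \cite{DGKM} and again in \cite{W}. It follows that $\sdepth S/I\geq\min\{\depth S/I,3\}$ for squarefree $I$, and that the example of \cite{DGKM} has the least possible dimension.

\section{Interval partitions and Alexander duality}

Let $V$ be a set of $n$ elements and $S=K[x_v: v\in V]$. For $F\subset V$ put $x_F=\prod_{v\in F}x_v$. For a family $\cQ\subset 2^V$ we set
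\[
\ov{\cQ}=2^V\setminus\cQ\qquad\text{and}\qquad \cQ^*=\{V\setminus F: F\in\cQ\}.
\]
A \emph{partition} of $\cQ$ always means a partition into intervals $[F,G]=\{H: F\subset H\subset G\}$. We call $F$ the \emph{bottom} and $G$ the \emph{top} of $[F,G]$. Once a partition is fixed, $[B^-,B^+]$ denotes the interval containing $B\in\cQ$. Let $h(\cQ)$ be the least $d\geq 0$ such that $\cQ$ has a partition whose bottoms all have at most $d$ elements. Thus $h(\cQ)\leq n$.

A \emph{complex} on $V$ is a nonempty family closed under taking subsets; it need not contain all singletons. A \emph{filter} is a family closed under taking supersets. A family is \emph{convex} if it is the difference of two nested filters. A nonempty convex family $\cQ$ defines a squarefree module $K[\cQ]$, a quotient of two squarefree monomial ideals, whose $K$-basis consists of the monomials with support in $\cQ$. We write $r(\cQ)=\reg K[\cQ]$. For a complex $\Delta\neq 2^V$ we have $K[\Delta]=S/I_\Delta$ and $K[\ov\Delta]=I_\Delta$.

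The Alexander dual of $K[\cQ]$ is $K[\cQ^*]$. The next lemma is the case of the duality of \cite{SJ} that we need; compare also \cite{HSY,HVZ}.

\begin{Lemma}\label{dual}
If $\cQ$ is nonempty and convex, then $\hreg K[\cQ]=h(\cQ)$ and $\sdepth K[\cQ^*]=n-h(\cQ)$.
\end{Lemma}

\begin{proof}
A partition of $\cQ$ into intervals $[F_i,G_i]$ gives the Stanley decomposition $\bigoplus_i x_{F_i}K[x_v: v\in G_i]$. Conversely, the graded components of $K[\cQ]$ have dimension at most one. So any Stanley decomposition has the form $\bigoplus_i u_iK[Z_i]$ with monomials $u_i$, and it partitions the monomial basis. Keeping only the squarefree monomials, we get a partition of $\cQ$ into the intervals $[\supp u_i,\ \supp u_i\cup\{v:x_v\in Z_i\}]$ with $u_i$ squarefree.

Hence $\hreg K[\cQ]=h(\cQ)$, and $\sdepth K[\cQ]$ is the maximum, over all partitions, of the least size of a top. Apply the second statement to $\cQ^*$, and note that $F\mapsto V\setminus F$ exchanges tops and bottoms.
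\end{proof}

Let $\Delta\neq 2^V$ be a complex, and let $I=K[\Delta^*]$ be the Alexander dual ideal of $I_\Delta$. Then $S/I=K[(\ov\Delta)^*]$. Terai's theorem \cite{T} states that $\projdim S/I=\reg I_\Delta$, and this number is $r(\Delta)+1$. Therefore $\depth S/I=n-r(\Delta)-1$ and $\depth I=n-r(\Delta)$. By Lemma \ref{dual},
\begin{equation}\label{gaps}
\begin{aligned}
\sdepth I-\depth I&=\reg S/I_\Delta-\hreg S/I_\Delta=r(\Delta)-h(\Delta),\\
\sdepth S/I-\depth S/I&=\reg I_\Delta-\hreg I_\Delta=r(\Delta)-(h(\ov\Delta)-1).
\end{aligned}
\end{equation}
We shall therefore study the triple
\[
\iota(\Delta)=\bigl(r(\Delta),\ h(\Delta),\ h(\ov\Delta)-1\bigr).
\]
Inequalities and maxima of triples are taken componentwise.

For disjoint sets $V,V'$ we identify $2^{V\cup V'}$ with $2^V\times 2^{V'}$. Powers $\cQ^k$ are formed on disjoint copies of $V$. We use the following standard facts, in which all arguments of $r$ are nonempty and convex.

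\begin{enumerate}
\item[(a)] $h(\cQ\sqcup\cQ')\leq\max\{h(\cQ),h(\cQ')\}$ and $h(\cQ\times\cQ')\leq h(\cQ)+h(\cQ')$.
\item[(b)] $r(\cQ\times\cQ')=r(\cQ)+r(\cQ')$, because the product corresponds to the tensor product over $K$. Taking $\cQ'=\{\emptyset\}$ shows that $r(\cQ)$ is unchanged when $V$ is enlarged.
\item[(c)] If $\cP$ is closed upwards in $\cQ$, then $K[\cP]$ is a submodule of $K[\cQ]$ with quotient $K[\cQ\setminus\cP]$. So $r(\cQ)\leq\max\{r(\cP),r(\cQ\setminus\cP)\}$.
\item[(d)] For a complex $\Delta$, the number $r(\Delta)$ is at most the largest size of a face. It does not increase on passing to a link or an induced subcomplex. This follows from Hochster's formulas, see \cite{BH,KM}.
\item[(e)] If $K[\cQ]$ is an ideal generated in degree $d$ with linear quotients, then $r(\cQ)=h(\cQ)=d$, see \cite{HT} and \cite[Section 3]{SJ}.
\item[(f)] For $U\neq\emptyset$ put $\partial U=2^U\setminus\{U\}$. Then $h(\partial U)=\lfloor |U|/2\rfloor$. By Lemma \ref{dual}, this is the theorem of \cite{BHKTY} that the maximal ideal in $u$ variables has Stanley depth $\lceil u/2\rceil$.
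\end{enumerate}

Our lower bounds come from restricting partitions. For $\cQ\subset 2^V\times 2^{V'}$ and $H\subset V'$, the \emph{fibre} of $\cQ$ over $H$ is $\{F\subset V:(F,H)\in\cQ\}$. Every interval of $2^V\times 2^{V'}$ is a product $[F,G]\times[F',G']$. Given a partition of $\cQ$, the first factors of those intervals for which $H\in[F',G']$ form a partition of the fibre. We call it the \emph{induced partition}. In particular, $h$ does not increase on passing to a fibre.

The next two lemmas will turn estimates for $\iota$ into exact values.

\begin{Lemma}\label{minor}
Let $\Delta$ be a complex on $V$, let $j\in\{2,3\}$, and let $p$ be an integer with $1\leq p\leq\iota(\Delta)_j$. Then there is a complex $\Delta'$ on a subset of $V$ with $\iota(\Delta')\leq\iota(\Delta)$ and $\iota(\Delta')_j=p$.
\end{Lemma}

\begin{proof}
We use induction on $|V|$, and may assume $\iota(\Delta)_j>p$. Choose $v\in V$. Let $\Delta_0,\Delta_1\subset 2^{V\setminus\{v\}}$ be the fibres of $\Delta$ over $\emptyset$ and $\{v\}$, that is, the deletion and the link of $v$. Their complements are the corresponding fibres of $\ov\Delta$. Together with (d), this gives $\iota(\Delta_i)\leq\iota(\Delta)$ whenever $\Delta_i$ is nonempty. By (a),
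\[
h(\Delta)\leq 1+\max_i h(\Delta_i)\qquad\text{and}\qquad h(\ov\Delta)\leq1+\max_i h(\ov{\Delta_i}).
\]
So for some $i$ we have $h(\Delta_i)\geq p$ if $j=2$, and $h(\ov{\Delta_i})\geq p+1$ if $j=3$. In both cases $\Delta_i$ is nonempty, and the induction hypothesis applies to it.
\end{proof}

\begin{Lemma}\label{union}
Let $\Delta_1,\Delta_2$ be complexes on disjoint sets $V_1,V_2$, and regard $\Delta=\Delta_1\cup\Delta_2$ as a complex on $V_1\cup V_2$. Then
\[
\max\{\iota(\Delta_1),\iota(\Delta_2)\}\leq\iota(\Delta)\leq\max\{\iota(\Delta_1),\iota(\Delta_2),(1,1,1)\}.
\]
\end{Lemma}

\begin{proof}
Each $\Delta_i$ is a fibre of $\Delta$ over $\emptyset$, and this gives the lower bound. The upper bound for $r$ follows from the exact sequence
\[
0\to K[\Delta]\to K[\Delta_1]\oplus K[\Delta_2]\to K\to 0.
\]
For any finite set $G$ we have $h(2^G\setminus\{\emptyset\})\leq1$, as one sees by ordering $G$ and grouping its subsets by their least element. Take optimal partitions of $\Delta_1$ and $\Delta_2$, and replace the interval $[\emptyset,G]$ of the second by such a partition of $2^G\setminus\{\emptyset\}$. This bounds $h(\Delta)$. Finally, $\ov\Delta$ is the disjoint union of $2^{V_1}\setminus\Delta_1$, $2^{V_2}\setminus\Delta_2$ and $(2^{V_1}\setminus\{\emptyset\})\times(2^{V_2}\setminus\{\emptyset\})$. The last family has $h\leq 2$.
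\end{proof}

\section{Stanley--Reisner rings of large $h$-regularity}

In this section we construct complexes $\Delta$ for which $h(\Delta)$ is much larger than $r(\Delta)$ and $h(\ov\Delta)$. We begin with the ideals
\[
(x_2x_3x_6,\ x_1x_3x_6,\ x_1x_4x_6,\ x_1x_4x_5)\ \subset\ (x_3x_4,\ x_1x_3,\ x_2x_3,\ x_4x_5,\ x_4x_6).
\]
Let $\cJ\subset\cI$ be the corresponding filters on $\{1,\ldots,6\}$. The family $\cI\setminus\cJ$ is the relative complex of \cite[Remark 3.6]{DGKM}, with the vertices $9,8,1,4,5,7$ renamed $1,\ldots,6$.

Both ideals have linear quotients in the order shown. The successive colon ideals are $(x_2)$, $(x_3)$, $(x_6)$ for the first, and $(x_4)$, $(x_1,x_4)$, $(x_3)$, $(x_3,x_5)$ for the second. Hence
\[
r(\cJ)=h(\cJ)=3,\qquad r(\cI)=h(\cI)=2,\qquad r(\cI\setminus\cJ)\leq\max\{r(\cI),r(\cJ)-1\}=2.
\]
The members of $\cI\setminus\cJ$ with more than three elements are $1234$, $1235$, $2345$, $2456$, $3456$. Pairing them with $134$, $135$, $234$, $246$, $346$, respectively, shows that $h(\cI\setminus\cJ)\leq3$.

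Let $U$ be a set of ten new elements. On $V_0=\{1,\ldots,6\}\cup U$ define
\[
\cP_0=\cJ\times 2^U,\qquad \cQ_0=(\cI\setminus\cJ)\times\{U\},\qquad \cR_0=\cP_0\sqcup\cQ_0 .
\]
Then $\cP_0$ and $\cR_0$ are filters, and $\cR_0=(\cI\times\{U\})\sqcup(\cJ\times\partial U)$. Consequently
\begin{equation}\label{costs}
r(\cP_0)\leq 3,\quad r(\cQ_0)\leq 12,\quad h(\cP_0)\leq 3,\quad h(\cQ_0)\leq 13,\quad h(\cR_0)\leq 12 .
\end{equation}
Put $\cB_0=\{135,134,346,246\}\times\{U\}\subset\cQ_0$. We write $\mathbf 1_{\cP}$ for the indicator function of a family $\cP$.

\begin{Lemma}\label{four}
Every partition of $\cR_0$ satisfies $\sum_{B\in\cB_0}\bigl(|B^-|+\mathbf 1_{\cP_0}(B^+)\bigr)\geq 49$.
\end{Lemma}

\begin{proof}
For $B\in\cB_0$ we have $B^-\in\cQ_0$, so $|B^-|\geq12$. Suppose that all four summands equal $12$. Then each $B^-$ is one of $(13,U)$, $(34,U)$, $(46,U)$. So two members of $\cB_0$ have the same bottom, and hence lie in the same interval. They must be consecutive in the list $135,134,346,246$. The unions of consecutive sets are $1345$, $1346$, $2346$, and all three belong to $\cJ$. Thus the top of this interval lies in $\cP_0$, a contradiction.
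\end{proof}

In a complex containing $\cR_0$, an interval may start below $\cR_0$, and then Lemma \ref{four} does not apply. As in \cite[Theorem 3.1]{DGKM}, we make this rare by gluing many copies which have few faces below them. That theorem glues along an induced subcomplex, which is not available here. Instead we label the vertices as in the secret sharing scheme of Ito, Saito and Nishizeki \cite{ISN}.

\begin{Proposition}\label{glue}
There are a finite set $W$, a complex $X=\cA\sqcup\cQ\sqcup\cP$ on $W$ and a nonempty family $\cB\subset\cQ$ with the following properties, where $\cR=\cQ\sqcup\cP$.
\begin{enumerate}
\item[(i)] $\cA$ and $\cA\sqcup\cQ$ are complexes.
\item[(ii)] $r(\cP)\leq3$, $r(\cQ)\leq12$, $h(\cP)\leq3$, $h(\cQ)\leq13$ and $h(\cR)\leq12$.
\item[(iii)] For every partition of $X$, the average of $|B^-|+\mathbf 1_{\cP}(B^+)$ over $B\in\cB$ is at least $61/5$.
\end{enumerate}
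\end{Proposition}

\begin{proof}
Let $\cA_0$ be the complex $2^{V_0}\setminus\cR_0$, put $N=245|\cA_0|$, and let $\Lambda$ be the set of all maps $c\colon\cA_0\to\{1,\ldots,N\}$. For $c\in\Lambda$ and $v\in V_0$ set
\[
\varphi_c(v)=\bigl(v,\ c|_{\{A\in\cA_0\,:\,v\notin A\}}\bigr).
\]
Let $W$ be the set of all these pairs. Each $\varphi_c\colon V_0\to W$ is injective. Let $X,\cA,\cQ,\cP,\cB$ be the unions over $c\in\Lambda$ of the images under $\varphi_c$ of $2^{V_0},\cA_0,\cQ_0,\cP_0,\cB_0$, respectively. The projection $W\to V_0$ sends $\varphi_c(F)$ to $F$. Hence $X=\cA\sqcup\cQ\sqcup\cP$, and (i) holds.

Let $F\in\cR_0$. No $A\in\cA_0$ contains $F$, so every value $c(A)$ can be read off from $\varphi_c(v)$ for some $v\in F$. Therefore
\begin{equation}\label{sep}
F\in\cR_0\ \text{ and }\ \varphi_c(F)\subset\varphi_{c'}(V_0)\quad\Longrightarrow\quad c=c'.
\end{equation}
So the copies $\varphi_c(\cR_0)$ are disjoint, and there are no inclusions between members of different copies. Thus $K[\cP]$ and $K[\cQ]$ are the direct sums of the modules $K[\varphi_c(\cP_0)]$ and $K[\varphi_c(\cQ_0)]$, respectively. Now (ii) follows from \eqref{costs}, (a) and (b).

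On the other hand, for $A\in\cA_0$ the set $\varphi_c(A)$ does not depend on the value $c(A)$. Hence
\[
|\cA|\leq|\cA_0|\,|\Lambda|/N=|\Lambda|/245.
\]
Fix a partition of $X$. By \eqref{sep}, an interval which meets $\varphi_c(\cR_0)$ has its top in $\varphi_c(\cR_0)$, so it meets no other copy. At most $|\cA|$ intervals have their bottom in $\cA$. Therefore, for at least $\frac{244}{245}|\Lambda|$ maps $c$, every interval meeting $\varphi_c(\cR_0)$ is contained in it. Lemma \ref{four} applies to each of these copies. Since $|\cB|=4|\Lambda|$, the average in (iii) is at least $\frac{244}{245}\cdot\frac{49}{4}=\frac{61}{5}$.
\end{proof}

We now take a power of $X$ and delete some of its faces with many coordinates in $\cP$. The threshold is low enough for (iii) to give a lower bound, and high enough for the deleted faces to have a partition with small bottoms. One more factor removes the influence of $\cA$ and $\ov X$, about which we know nothing.

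\begin{Theorem}\label{big}
There is an integer $\alpha\geq 2$ such that for every $m\geq2$ there is a complex $\Delta$, on a set of at most $3\alpha m$ elements, which over every field satisfies
\[
r(\Delta)\leq\alpha m,\qquad h(\ov\Delta)-1\leq\alpha m,\qquad h(\Delta)\geq(\alpha+1)m.
\]
\end{Theorem}

\begin{proof}
We use the notation of Proposition \ref{glue}. Put $\alpha=10|W|+120$ and $t=10m|W|$, so that $\alpha m=t+120m$. The complex $X^{10m}$ lives on a set of $t$ elements. For $F=(F_1,\ldots,F_{10m})\in\cR^{10m}$ let $s(F)$ be the number of indices $i$ with $F_i\in\cP$. Define
\[
\cA'=X^{10m}\setminus\cR^{10m},\qquad
\cQ'=\{F\in\cR^{10m}:s(F)<m\},\qquad
\cP'=\cR^{10m}\setminus\cQ'.
\]
By (i), both $\cA'$ and $\cA'\sqcup\cQ'$ are complexes. Let $T$ be a set of $2t$ new elements and $\Gamma=\{H\subset T:|H|\leq t\}$. Then
\[
\Delta=(\cA'\times2^T)\sqcup(\cQ'\times\Gamma)
\]
is a complex on a set of $3t\leq 3\alpha m$ elements.

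For $\sigma\subset\{1,\ldots,10m\}$ let $\cR_\sigma$ be the product whose $i$-th factor is $\cP$ for $i\in\sigma$ and $\cQ$ for $i\notin\sigma$. Then $\cQ'$ is the disjoint union of the $\cR_\sigma$ with $|\sigma|<m$, and $\cP'$ is the disjoint union of the others.

\smallskip
\emph{The bound for $r(\Delta)$.}
By (ii) and (b) we have $r(\cR_\sigma)\leq120m$ for all $\sigma$. List the $\cR_\sigma$ contained in $\cQ'$ in order of decreasing $|\sigma|$. Each initial union is closed upwards in $\cQ'$, so $r(\cQ')\leq120m$ by (c). By (d) we have $r(\Gamma)\leq t$ and $r(\cA')\leq t$. As $\cQ'\times\Gamma$ is closed upwards in $\Delta$, we get
\[
r(\Delta)\leq\max\{r(\cA'),\ r(\cQ')+r(\Gamma)\}\leq t+120m.
\]

\smallskip
\emph{The bound for $h(\ov\Delta)$.}
We have
\[
\ov\Delta=\bigl(\ov{X^{10m}}\times2^T\bigr)\sqcup\bigl(\cP'\times\Gamma\bigr)\sqcup\bigl(\cR^{10m}\times\ov\Gamma\bigr).
\]
The first family has $h\leq t$. For $|\sigma|\geq m$, property (ii) gives
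\[
h(\cR_\sigma)\leq3|\sigma|+13(10m-|\sigma|)\leq120m,
\]
so the second family has $h\leq120m+t$. Order $T$ and group the members of $\ov\Gamma$ by their $t+1$ least elements. The groups are intervals, so $h(\ov\Gamma)\leq t+1$. Since $h(\cR)\leq 12$, the third family has $h\leq120m+t+1$. Hence $h(\ov\Delta)\leq\alpha m+1$.

\smallskip
\emph{The bound for $h(\Delta)$.}
Fix a partition of $\Delta$. Choose $B=(B_1,\ldots,B_{10m})\in\cB^{10m}$ and a $t$-element set $H\subset T$ uniformly and independently. Then $(B,H)\in\Delta$. Write the interval containing it as $[B^-,B^+]\times[H^-,H^+]$.

First fix $H$ and all $B_j$ with $j\neq i$. Since these $B_j$ lie in $\cQ$ and $m\geq2$, the corresponding fibre of $\Delta$ is all of $X$. We apply (iii) to the induced partition, average over the fixed data, and sum over $i$. This gives
\[
\EE\Bigl(|B^-|+\sum_{i=1}^{10m}\mathbf 1_{\cP}(B_i^+)\Bigr)\geq 10m\cdot\frac{61}{5}=122m.
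\]
The set $B^+$ lies in $\cA'\sqcup\cQ'$ and contains $B\notin\cA'$, so $B^+\in\cQ'$. Hence the inner sum is at most $m-1$, and $\EE|B^-|\geq121m+1$.

Next fix $B$. The corresponding fibre is $\Gamma$. The $t$-element sets are maximal in $\Gamma$, so they are the tops of distinct intervals of the induced partition. The interval $[H^-,H]$ contains exactly $t-|H^-|$ sets of size $t-1$. Therefore
\[
\EE\,(t-|H^-|)\leq\binom{2t}{t-1}\Big/\binom{2t}{t}<1.
\]
Altogether $\EE(|B^-|+|H^-|)>t+121m=(\alpha+1)m$. So some bottom has at least $(\alpha+1)m$ elements.
\end{proof}

\section{The range of Stanley depth and $h$-regularity}

In Theorem \ref{big} the second entry of $\iota(\Delta)$ dominates the other two. We now give complexes in which the third or the first entry dominates.

A pure complex is \emph{partitionable} if it has a partition all of whose tops are facets. By \cite[Theorem 3.5 and Remark 3.7]{DGKM} there is a complex $\Omega$ with $f$-vector $(1,16,71,98,42)$ which is not partitionable but is constructible, hence Cohen--Macaulay over every field. It has $16$ vertices and $228$ faces.

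\begin{Proposition}\label{join}
Let $\ell\geq 1$.
\begin{enumerate}
\item[(i)] The ring $K[\Omega^\ell]$ is Cohen--Macaulay of dimension $4\ell$, and $\sdepth K[\Omega^\ell]\leq4\ell-\ell/228$.
\item[(ii)] There is a complex $\Delta$ on $24\ell$ elements which over every field satisfies $r(\Delta)\leq20\ell$, $h(\Delta)\leq20\ell$ and $h(\ov\Delta)\geq20\ell+\ell/228$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The filter $\cL=\Omega^*$ has $228$ members, each with at least $12$ elements. Since $\Omega$ is not partitionable, every partition of $\cL$ has a bottom with at least $13$ elements. So in every partition the average of $|B^-|$ over $B\in\cL$ is at least $12+1/228$. Given a partition of $\cL^\ell$, apply this to the fibres in each of the $\ell$ coordinates and add the results. We obtain
\[
h(\cL^\ell)\geq12\ell+\ell/228.
\]
By Lemma \ref{dual} this is the inequality in (i). The ring $K[\Omega^\ell]$ is the $\ell$-th tensor power of $K[\Omega]$, so it is Cohen--Macaulay of dimension $4\ell$.

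For (ii), take a set $U$ of $8\ell$ new elements and define $\Delta$ by $\ov\Delta=\cL^\ell\times\{U\}$. Then $h(\ov\Delta)=h(\cL^\ell)+8\ell$. Terai's theorem gives $r(\cL)=\projdim K[\Omega]=12$, so $r(\Delta)=r(\ov\Delta)-1=20\ell-1$. Finally,
\[
\Delta=\bigl(\ov{\cL^\ell}\times2^U\bigr)\sqcup\bigl(\cL^\ell\times\partial U\bigr),
\]
and (f) gives $h(\Delta)\leq16\ell+4\ell$.
\end{proof}

\begin{Lemma}\label{ci}
For every integer $p\geq0$ there is a complex $\Delta$ on $p+2$ elements such that $r(\Delta)=p$ over every field, and both $h(\Delta)$ and $h(\ov\Delta)$ are at most $\frac34(p+2)$.
\end{Lemma}

\begin{proof}
Let $\Delta=\partial U\times\partial U'$, where $|U|=\lceil p/2\rceil+1$ and $|U'|=\lfloor p/2\rfloor+1$. Then $I_\Delta=(x_U,x_{U'})$ is a complete intersection, so $r(\Delta)=p$. The other two bounds follow from (a), (f) and the decomposition $\ov\Delta=(\{U\}\times2^{U'})\sqcup(\partial U\times\{U'\})$.
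\end{proof}

We can now prove the main result of the paper.

\begin{Theorem}\label{main}
There is a constant $C$ with the following property. Let $a,b$ be integers, let $n\geq C(|a|+|b|+1)$, and let $S=K[x_1,\ldots,x_n]$. Then there is a nonzero proper squarefree monomial ideal $I\subset S$ with
\[
\sdepth I=\depth I+a\qquad\text{and}\qquad\sdepth S/I=\depth S/I+b.
\]
Its Alexander dual ideal $\tilde I$ satisfies
\[
\hreg S/\tilde I=\reg S/\tilde I-a\qquad\text{and}\qquad\hreg\tilde I=\reg\tilde I-b.
\]
The generators of $I$ can be chosen independently of $K$.
\end{Theorem}

\begin{proof}
Let $\alpha$ be as in Theorem \ref{big}. Put $k=|a|+|b|+1$, $L=4560\,\alpha k$ and $C=6\cdot4560\,\alpha$, so that $n\geq6L$. The integers
\[
p_1=L+\max\{0,a,b\},\qquad p_2=p_1-a,\qquad p_3=p_1-b
\]
all lie between $L$ and $L+k$. We choose three complexes on disjoint sets.

Since $\frac34(L+k+2)\leq L$, Lemma \ref{ci} gives a complex $\Delta_1$ on at most $L+k+2$ elements with $\iota(\Delta_1)\leq(p_1,L,L)$ and equality in the first entry.

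Apply Theorem \ref{big} with $m=4560k$, so that $\alpha m=L$ and $(\alpha+1)m\geq p_2$. Lemma \ref{minor} then gives a complex $\Delta_2$ on at most $3L$ elements with $\iota(\Delta_2)\leq(L,p_2,L)$ and equality in the second entry.

Apply Proposition \ref{join}(ii) with $\ell=228\,\alpha k$, so that $20\ell=L$ and $20\ell+\ell/228-1\geq L+k\geq p_3$. Lemma \ref{minor} then gives a complex $\Delta_3$ on at most $6L/5$ elements with $\iota(\Delta_3)\leq(L,L,p_3)$ and equality in the third entry.

Together these complexes use fewer than $6L$ elements. Let $\Delta_4=\{\emptyset\}$, on as many further elements as are needed to reach $n$. Then $\iota(\Delta_4)=(0,0,0)$. By Lemma \ref{union}, the complex $\Delta=\Delta_1\cup\cdots\cup\Delta_4$ has $\iota(\Delta)=(p_1,p_2,p_3)$. It is not a full simplex, because $p_1>0$. By \eqref{gaps}, the ideal $\tilde I=I_\Delta$ and its Alexander dual ideal $I$ have the required properties. None of the choices depended on $K$.
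\end{proof}

Depth and Stanley depth lie between $0$ and $n$, so any ideal as in the theorem needs $n\geq\max\{|a|,|b|\}$. The condition on $n$ is therefore optimal up to the value of $C$.

\begin{Corollary}\label{false}
There is a constant $c>0$ such that, for all large $n$ and over every field, each of the inequalities \eqref{c1}--\eqref{c4} fails by at least $cn$ for some squarefree monomial ideal in $n$ variables. A single ideal serves for \eqref{c1}, \eqref{c2} and \eqref{c3}.
\end{Corollary}

\begin{proof}
Let $d$ be the largest integer with $n\geq C(3d+4)$, and take $a=-2d-2$ and $b=-d-1$ in Theorem \ref{main}. Since $\depth I=\depth S/I+1$, we get $\sdepth S/I-\sdepth I=b-a-1=d$. So $I$ violates each of \eqref{c1}--\eqref{c3} by at least $d$, and $\tilde I$ violates \eqref{c4} by $2d+2$.
\end{proof}

Katth\"an \cite{K2} also conjectured that the Betti poset of $I$ determines $n-\sdepth I$ and $n-\sdepth S/I$, and he proved that this implies \eqref{c1} and \eqref{c3}. Hence that conjecture is false as well.

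\begin{Remark}
The constant $C$ given by the proof is very large, and we have not tried to reduce it. Theorem \ref{main} concerns differences and does not settle the corresponding problem for ratios. We do not know whether $\sdepth(S/I)/\depth(S/I)$ can be arbitrarily close to $0$, or whether $\hreg(I)/\reg(I)$ can be arbitrarily large.
\end{Remark}

\section{Cohen--Macaulay complexes of dimension two}

The complex $\Omega$ has dimension three. Cohen--Macaulay complexes of dimension at most one are shellable, and so partitionable. We settle the remaining dimension.

\begin{Theorem}\label{two}
Every two-dimensional simplicial complex which is Cohen--Macaulay over some field $K$ is partitionable.
\end{Theorem}

\begin{proof}
Let $\Delta$ be such a complex and $V$ its set of vertices. By Reisner's criterion \cite[Section 5.3]{BH}, $\Delta$ is pure and connected, $H^1(\Delta;K)=0$, and the link of every vertex is connected. In particular, the graph of $\Delta$ stays connected when any one vertex is removed. Let $\delta$ be the simplicial coboundary map over $K$. For a set $D$ of edges or of triangles, $K^D$ denotes the space of cochains supported on $D$.

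For $W\subset V$ let $E(W)$ be the set of edges not contained in $W$. Let $\cT$ be a set of triangles of $\Delta$. Call $(W,\cT)$ \emph{admissible} if $|W|\geq3$ and the following holds: whenever $z\in K^{E(W)}$ and $\delta z$ vanishes on $\cT$, we have $z=\delta f$ for some $f\colon V\to K$ which vanishes on $W$.

\smallskip
\emph{Claim.} If $(W,\cT)$ is admissible, then the family consisting of the vertices outside $W$, the edges in $E(W)$ and the triangles in $\cT$ has a partition all of whose tops lie in $\cT$.
\smallskip

The claim implies the theorem. Indeed, let $W$ be a triangle of $\Delta$ and $\cT$ the set of all other triangles. If $z\in K^{E(W)}$ and $\delta z$ vanishes on $\cT$, then $z$ is a cocycle. So $z=\delta f$ with $f$ constant on $W$, and we may subtract this constant. Thus $(W,\cT)$ is admissible, and it remains to add the interval $[\emptyset,W]$.

We prove the claim by induction on $|V\setminus W|$. If $W=V$, each triangle of $\cT$ is an interval by itself. Otherwise let $Y$ be a connected component of the graph induced on $V\setminus W$. Since the graph of $\Delta$ is connected and has no cut vertex, $Y$ has two distinct neighbours $a,a'\in W$. Define $z\in K^{E(W)}$ by $z(a,y)=1=-z(y,a)$ for all edges $\{a,y\}$ with $y\in Y$, and $z=0$ on all other edges.

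Suppose that $z=\delta f$ with $f|_W=0$. Then $f$ is constant on $Y$. An edge from $a$ to $Y$ shows that the constant is $1$, while an edge from $a'$ to $Y$ shows that it is $0$. This is impossible. By admissibility, $\delta z$ is therefore nonzero on some $\tau\in\cT$. We can write $\tau=\{a,v,b\}$ with $v\in Y$. If $b\notin W$, then $b\in Y$ and $z(a,v)+z(v,b)+z(b,a)=0$, contrary to the choice of $\tau$. Hence $b\in W$.

Put $W'=W\cup\{v\}$, and let $D$ be the set of edges joining $v$ to $W\setminus\{a,b\}$. Then
\[
E(W)=E(W')\sqcup D\sqcup\bigl\{\{v,a\},\{v,b\}\bigr\}.
\]
Let $B=\{\delta f: f|_{W'}=0\}$, and choose a subspace $Z$ with $K^{E(W')}=B\oplus Z$. Consider the map
\[
Z\oplus K^D\longrightarrow K^{\cT\setminus\{\tau\}},\qquad u\longmapsto(\delta u)|_{\cT\setminus\{\tau\}}.
\]
Let $u$ be in its kernel. Since $u$ vanishes on the three edges of $\tau$, the cochain $\delta u$ vanishes on all of $\cT$. So $u=\delta f$ with $f|_W=0$, and $f(v)=u(a,v)=0$. Thus $u\in B\cap(Z\oplus K^D)=0$, and the map is injective.

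Choose a nonzero maximal minor of this map and take its Laplace expansion along the columns indexed by $D$. A nonzero term yields disjoint sets $\cT',\cT''\subset\cT\setminus\{\tau\}$ such that $\delta$ induces isomorphisms
\[
Z\longrightarrow K^{\cT'}\qquad\text{and}\qquad K^D\longrightarrow K^{\cT''}.
\]
As $\delta B=0$, the first isomorphism shows that $(W',\cT')$ is admissible. A nonzero term in the determinant of the second gives a bijection $D\to\cT''$, $e\mapsto\tau_e$, with $e\subset\tau_e$.

Take the partition for $(W',\cT')$ given by the induction hypothesis. Add the interval $[\{v\},\tau]$, the intervals $[e,\tau_e]$ for $e\in D$, and the unused triangles of $\cT$ as one-element intervals. This proves the claim.
\end{proof}

\begin{Corollary}\label{three}
Every proper squarefree monomial ideal $I\subset S$ satisfies
\[
\sdepth S/I\geq\min\{\depth S/I,\ 3\}.
\]
The number $3$ cannot be replaced by $4$.
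\end{Corollary}

\begin{proof}
Write $I=I_\Delta$ and $d=\min\{\depth S/I,3\}$. Since $d\leq\depth K[\Delta]$, the faces of $\Delta$ with at most $d$ elements form a Cohen--Macaulay complex of dimension $d-1$, see \cite[Exercise 5.1.23]{BH}. It is partitionable, by Theorem \ref{two} if $d=3$ and by shellability if $d\leq2$. Adding the larger faces as one-element intervals gives a partition of $\Delta$ whose tops all have at least $d$ elements. Hence $\sdepth S/I\geq d$. The last assertion is shown by the complex $\Omega$ of \cite{DGKM}.
\end{proof}

\end{document}
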